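\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Sol}{\operatorname{Sol}}

\title{Rigidity for fibred partially hyperbolic systems\\ with fibres of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

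\begin{document}
\maketitle

\begin{abstract}
Consider an accessible, volume-preserving, fibred partially hyperbolic diffeomorphism whose centre Lyapunov exponents are all equal. Assume that it is $C^2$ and centre-bunched if the fibre has dimension at most $2$, and $C^3$ and $2$-bunched otherwise. We prove that, up to a finite cover, the centre leaves split into homogeneous manifolds on which the dynamics has one of four explicit forms. In particular, the fibre has zero simplicial volume. If the map is symplectic, or its centre foliation is absolutely continuous, then a finite cover is a tower of isometric and affine toral extensions, and the fundamental group of the fibre is virtually polycyclic. For surface fibres we give the full list of normal forms. It includes the case of an invariant line field, which Chakraborty and Viana left open.
\end{abstract}

\tableofcontents

\section{Introduction}

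This paper is about conservative partially hyperbolic diffeomorphisms whose centre leaves are the fibres of a bundle with compact fibre $S$. Two questions guide it.
\emph{For which manifolds $S$ can all the centre Lyapunov exponents be equal?}
\emph{What does the map look like when they are?}

The basic tool for such questions is the Invariance Principle of Ledrappier~\cite{Led86}, Bonatti, G\'omez-Mont, Viana~\cite{BGV03}, Avila, Viana~\cite{AV10} and Avila, Santamaria, Viana~\cite{ASV13}. It turns equality of exponents into invariance of measures under the stable and unstable holonomies. Kalinin, Sadovskaya~\cite{KS13} showed that fibre-bunched linear cocycles with a single exponent admit a continuous amenable reduction. Avila, Viana, Wilkinson~\cite{AVW22} studied the disintegration of volume along the fibres. They obtained rigidity for circle fibres, and a partial description of the disintegration in higher dimension.

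The closest work is that of Chakraborty, Viana~\cite{CV22}, who take $S$ to be an orientable surface. They prove that an accessible centre-bunched system has distinct centre exponents unless it preserves a conformal structure, a line field or a pair of line fields on the fibres. Hence the exponents are distinct when the genus is at least $2$. For conformal structures, and for maps near certain skew-products, they construct conjugacies to affine or M\"obius models. They leave open whether line fields lead to any rigidity.

We remove the restriction on the dimension of $S$, and we obtain normal forms in every alternative. Theorem~\ref{thm.general} gives the structure forced by equal exponents. Corollary~\ref{cor.topology} deduces that the exponents cannot all be equal if $S$ has positive simplicial volume, which for surfaces is the genus condition. Theorem~\ref{thm.tower} describes the whole fibre when the map is symplectic or has absolutely continuous centre foliation. Theorem~\ref{thm.surface} treats surfaces under exactly the hypotheses of the main theorem of~\cite{CV22}. We know of no earlier topological restriction of this kind for $\dim S\ge3$. In those dimensions we need one more degree of smoothness and of bunching than~\cite{CV22}; see Section~\ref{s.examples} for this and the other limits of our results.

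The proofs study the group generated by the dynamics and the holonomies, in the spirit of Brin~\cite{Bri75}. It acts transitively on $S$ with amenable linear isotropy, but it may be infinite-dimensional. The main step shows that on a minimal piece of $S$ it acts through a Lie group, with one explicit exception. Several ingredients are borrowed. The use of homogeneity to gain smoothness comes from Wilkinson~\cite{Wil13} and~\cite{AVW22}. Effros' theorem was applied to homogeneous foliated spaces by Clark, Hurder~\cite{CH13}. The blow-up in Section~\ref{s.leaves} follows the pattern of the Ferrand--Obata theorem~\cite{Fer96}. Lie groups are also built from invariant leaves, for higher rank actions, in~\cite{DSVX}.

The statements are in Section~\ref{s.statement} and the tools in Section~\ref{s.preliminaries}. Section~\ref{s.group} reduces everything to group actions, which are classified in Sections~\ref{s.primitive} and~\ref{s.surfaces}. Section~\ref{s.proofs} completes the proofs, and Section~\ref{s.examples} contains examples and open problems.

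\section{Definitions and statement of results}\label{s.statement}

\subsection{Fibred partially hyperbolic systems}

Let $N$ be a closed connected manifold. A diffeomorphism $f:N\to N$ is \emph{partially hyperbolic} if there are a non-trivial invariant splitting $TN=E^s\oplus E^c\oplus E^u$, a Riemannian metric, and positive continuous functions $\nu,\hat\nu<1$ and $\gamma,\hat\gamma$ such that
\[
\|Df\,v^s\|<\nu<\gamma<\|Df\,v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df\,v^u\|
\]
for all unit vectors $v^*\in E^*$. It is \emph{$r$-bunched} if the functions can be chosen so that
\[
\nu<\gamma^r,\qquad \hat\nu<\hat\gamma^r,\qquad \nu<\gamma\hat\gamma^r,\qquad \hat\nu<\hat\gamma\gamma^r .
\]
For $r=1$ this is centre bunching, and $2$-bunching implies it. Both conditions hold on a $C^1$-neighbourhood of any partially hyperbolic map that is isometric on $E^c$. We call $f$ \emph{accessible} if any two points are joined by a path made of finitely many arcs in stable or unstable leaves. We call it \emph{fibred} if it permutes the fibres of a continuous bundle $\pi:N\to B$, and these are $C^1$ submanifolds tangent to $E^c$. The induced homeomorphism of $B$ is the \emph{base map}.

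The fibre $S$ is a closed connected manifold of dimension $d\ge1$. We set
\[
r=1\ \text{ if } d\le2,\qquad r=2\ \text{ if } d\ge3 .
\]
Let $\cF(N,S)$ be the set of $C^{r+1}$, $r$-bunched, accessible, fibred systems that preserve a probability $\mu$ in the Lebesgue class. They are ergodic~\cite{BW10}, so their $d$ centre Lyapunov exponents are constant $\mu$-almost everywhere. A \emph{finite cover} of $f$ is a lift $\hat f$ of $f$ to a finite covering space $\hat N$ of $N$, which need not be connected.

\subsection{Extensions}

Let $A$ be a group of homeomorphisms of a closed connected manifold $X$. Let $N_0\to N_1$ be a bundle with fibre $X$ which semiconjugates homeomorphisms $f_0$ and $f_1$. We say that $f_0$ is an \emph{$A$-extension} of $f_1$ if there is a set of \emph{charts}, that is, homeomorphisms from $X$ onto fibres, such that:
\begin{itemize}
\item the charts of each fibre form one orbit of $A$ under precomposition;
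\item every chart is uniformly approximated by charts of all sufficiently close fibres;
\item if $\xi$ is a chart then so is $f_0\circ\xi$.
\end{itemize}
Thus $f_0$ acts between fibres by elements of $A$. Four \emph{types} of groups, and of extensions, will occur.
\begin{description}
\item[Isometric:] $A$ is a compact Lie group acting transitively on $X$.
\item[Affine:] $X=\TT^n$ and $A$ is its affine group.
\item[Projective:] $A$ is a Lie group whose identity component $A^0$ is semisimple, non-compact and transitive. Moreover, $X$ is an equivariant finite cover of a compact $A^0$-orbit in the Grassmannian of a linear representation. The M\"obius group of the sphere is an example.
\item[Sliding:] $X=\TT^n$ and $A$ consists of the homeomorphisms of the form
\begin{equation}\label{eq.sliding}
v\mapsto Pv+c+\varphi(v)w .
\end{equation}
Here $w\in\RR^n$ is a fixed vector with rationally independent entries, $P\in\GL(n,\ZZ)$ preserves $\RR w$, and $\varphi:\TT^n\to\RR$ is continuous. For $n=1$ this is the group of all circle homeomorphisms, and we speak of a \emph{circle extension}.
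\end{description}
All the fibrations and sets of charts obtained below are also preserved by the stable and unstable holonomies.

\subsection{Fibres of any dimension}

\begin{mainthm}\label{thm.general}
Every $f\in\cF(N,S)$ has at least one of the following properties:
\begin{itemize}
\item[(1)] the centre Lyapunov exponents of $f$ are not all equal;
\item[(2)] some finite cover $\hat f:\hat N\to\hat N$ is an isometric, affine, projective or sliding extension, along a bundle $\hat N\to N_1$ whose fibres are $C^1$ submanifolds, of positive dimension, of the centre leaves.
\end{itemize}
\end{mainthm}

\begin{maincor}\label{cor.topology}
Suppose that the centre exponents of $f\in\cF(N,S)$ are all equal. Then $S$ has zero simplicial volume. If $S$ is aspherical, then some finite-index subgroup of $\pi_1(S)$ has a non-trivial normal abelian subgroup.
\end{maincor}

In particular, if $S$ carries a metric of negative curvature then every $f\in\cF(N,S)$ has at least two different centre exponents.

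\subsection{Rigidity -- towers}

We say that the centre foliation is \emph{absolutely continuous} if the conditional measures of $\mu$ on the fibres are absolutely continuous. This holds for all smooth skew-products.

\begin{mainthm}\label{thm.tower}
Let $f\in\cF(N,S)$ be symplectic, or have absolutely continuous centre foliation. Then at least one of the following holds:
\begin{itemize}
\item[(1)] $f$ has both a positive and a negative centre exponent;
\item[(2)] there are a finite cover $f_0:N_0\to N_0$ of $f$ and bundles
\[
N_0\to N_1\to\dots\to N_k,\qquad k\le d,
\]
where $N_k$ is the space of centre leaves of $f_0$, such that $f_0$ descends to maps $f_i:N_i\to N_i$ and each $f_{i-1}$ is an isometric or affine extension of $f_i$.
\end{itemize}
In case (2) the group $\pi_1(S)$ is virtually polycyclic.
\end{mainthm}

The extra hypothesis cannot be dropped (Example~\ref{ex.SW}). The affine steps cannot be avoided, and ``polycyclic'' cannot be replaced by ``nilpotent'' (Example~\ref{ex.Sol}).

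\subsection{Rigidity -- surface fibres}

\begin{mainthm}\label{thm.surface}
Let $S$ be an orientable surface and $f\in\cF(N,S)$. Then either
\begin{itemize}
\item[(1)] the centre exponents are distinct and are continuous at $f$, as in~\cite{CV22},
\end{itemize}
or one of the following holds, after passing to a double cover if necessary:
\begin{itemize}
\item[(2)] $S$ is the sphere and $f$ is an extension of the base map by M\"obius and anti-M\"obius transformations;
\item[(3)] $S=\TT^2$ and $f$ is an affine or a sliding extension of the base map;
\item[(4)] $S=\TT^2$ and $f$ is a circle extension of a circle extension of the base map.
\end{itemize}
If $f$ is symplectic or has absolutely continuous centre foliation, then the extension may be taken isometric in (2) and affine in (3), and both extensions in (4) may be taken isometric.
\end{mainthm}

In the last situation, suitable coordinates on the fibres turn the fibre maps into $(u,v)\mapsto(\pm u+c,\pm v+\psi(u))$. The invariant line field in~\cite[Section~7]{CV22} is of this kind. No closeness to a skew-product is assumed.

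\section{Preliminaries}\label{s.preliminaries}

\subsection{Holonomies and the Invariance Principle}

Let $f\in\cF(N,S)$ and write $S_x=\pi^{-1}(x)$. The map $f$ is dynamically coherent. If $S_x$ and $S_y$ lie in the same centre-stable leaf, sliding along stable leaves defines a homeomorphism $h^s_{x,y}:S_x\to S_y$. The unstable holonomies $h^u_{x,y}$ are defined in the same way. See \cite[Section~3.2]{AVW22} and \cite[Section~4.1]{CV22}. By $r$-bunching, the fibres and the holonomies are $C^r$, and the local holonomies depend continuously on $(x,y)$ in the $C^r$ topology. See~\cite{HPS77,PSW97} and \cite[Section~2]{Wil13}.

\begin{theorem}[{\cite[Theorem~C]{ASV13}}]\label{t.IP}
Consider a continuous cocycle of $C^1$ diffeomorphisms over $f$, on a bundle with compact fibres, which has continuous invariant stable and unstable holonomies, uniformly H\"older on the fibres. Let $m$ be an invariant probability projecting to $\mu$, whose fibre exponents vanish almost everywhere. Then $m$ has a continuous disintegration which is invariant under the holonomies.
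\end{theorem}

\subsection{Homogeneous spaces}

A \emph{$C^r$ homogeneous space} $(X,G)$ is a closed $C^r$ manifold $X$ with a transitive action of a Polish group $G$, given by a continuous homomorphism $G\to\Diff^r(X)$. We write $G_Y$ for the stabiliser of a point or set $Y$, and $DG_p\subset\GL(T_pX)$ for the linear isotropy group.

Effros' theorem~\cite{Eff65} states that the orbit maps $g\mapsto gp$ are open. We use the following consequences.
\begin{itemize}
\item For each identity neighbourhood $U\subset G$ there is $\delta>0$ such that $\dist(p,q)<\delta$ implies $q\in Up$. Indeed, take $VV^{-1}\subset U$ and a Lebesgue number of the cover by the sets $Vp$.
\item If $X$ is connected, any point can be sent to any other by an element of a fixed set $\mathcal K\subset G$ on which $\|Dg^{\pm1}\|$ is bounded. Take a suitable power of a small $U$.
\item A subspace, norm or conformal structure at $p$ that is fixed by $DG_p$ extends to a continuous invariant field.
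\end{itemize}

\begin{theorem}[\cite{RSS96} for $r=1$, \cite{Wil13} in general]\label{t.RSS}
Let $Y$ be a locally compact subset of a $C^r$ manifold. Suppose that any point of $Y$ can be sent to any other by a local $C^r$ diffeomorphism that locally preserves $Y$. Then $Y$ is a $C^r$ submanifold.
\end{theorem}

\begin{lemma}\label{l.graph}
A continuous section of a $C^1$ bundle is $C^1$ if its graph is homogeneous, in the above sense, under local $C^1$ bundle diffeomorphisms. In particular, in a $C^2$ homogeneous space every invariant subbundle of $TX$ is $C^1$, and so is every invariant conformal structure on it.
\end{lemma}

\begin{proof}
The graph is a $C^1$ submanifold that projects homeomorphically onto the base. By Sard's theorem the projection has a regular point. By homogeneity all points are regular.
\end{proof}

Applied to a map and to its local inverses, the lemma shows that a local homeomorphism which intertwines two transitive $C^1$ actions is a local $C^1$ diffeomorphism.

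We call $(X,G)$ \emph{admissible} if $DG_p$ has amenable closure and fixes every oriented subspace whose orbit is finite.

\begin{lemma}\label{l.conformal}
An admissible space has a non-zero invariant subbundle $E\subset TX$ with an invariant conformal structure.
\end{lemma}

\begin{proof}
Let $E_p$ be a minimal non-zero $DG_p$-invariant subspace. By amenability there is an invariant probability on $\mathbb P(E_p)$. No proper non-zero subspace of $E_p$ has a finite orbit. By Furstenberg's lemma \cite[Section~3.2]{Zim84}, the image of $DG_p$ in $\operatorname{PGL}(E_p)$ is relatively compact. So it preserves a conformal structure.
\end{proof}

\subsection{Blocks}

A \emph{block} is a non-empty closed connected set $F\subset X$ such that each translate $gF$ is equal to $F$ or disjoint from it. A connected space of positive dimension is \emph{primitive} if its only blocks are the points and $X$.

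\begin{lemma}\label{l.blocks}
Let $(X,G)$ be a $C^r$ homogeneous space.
\begin{itemize}
\item[(a)] If $F$ is a block then $(F,G_F)$ is a $C^r$ homogeneous space, and the translates of $F$ are the fibres of a bundle $X\to X/F$. If $r=2$, this is a $C^1$ submersion onto a $C^1$ homogeneous space.
\item[(b)] Suppose that $G$ permutes the leaves of a foliation, or the orbits of a connected group of homeomorphisms. Then their closures are blocks.
\end{itemize}
\end{lemma}

\begin{proof}
The group $G_F$ is closed and transitive on $F$, so Theorem~\ref{t.RSS} applies. For $g$ near the identity, $gF$ is the graph of a section of a tubular neighbourhood of $F$. Two such graphs are equal or disjoint. By Effros' theorem they fill a neighbourhood of $F$ and vary continuously, which gives local triviality. If $r=2$, their tangent bundle is $C^1$ by Lemma~\ref{l.graph}, so they form a $C^1$ foliation. This proves (a).

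In (b), some closure is a minimal closed saturated set. By transitivity all of them are, so any two are equal or disjoint.
\end{proof}

\section{The holonomy group}\label{s.group}

Let $f\in\cF(N,S)$ and identify $S$ with one fibre. Consider all compositions of holonomies and of restrictions of $f^{\pm1}$ to fibres. Let $G$ be the closure in $\Diff^r(S)$ of those that map $S$ to itself. By accessibility, $(S,G)$ is a $C^r$ homogeneous space.

Let $\mathcal P_x$ be the set of maps $h\circ g$, where $g\in G$ and $h:S\to S_x$ is such a composition. It is a single $G$-orbit. Nearby fibres are joined by a local unstable holonomy followed by a local stable one, and these can be chosen continuously. So $x\mapsto\mathcal P_x$ has continuous local sections. Thus $N\to B$ is a bundle with structure group $G$, on which $f$ and the holonomies act by elements of $G$.

If $G'\subset G_p$ is a closed normal subgroup of finite index, then $\hat S=G/G'$ is a finite cover of $S$ and a $C^r$ homogeneous space. The associated bundle $\hat N$ is a finite cover of $N$, to which $f$ and the holonomies lift. A block $F\subset\hat S$ defines a quotient $N_F$ of $\hat N$, the associated bundle with fibre $\hat S/F$. We denote by $f_F$ the induced map.

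\begin{lemma}\label{l.dictionary}
Let $F\subset F'$ be blocks of $\hat S$. If $G_{F'}$ acts on $F'/F$ by elements of a group $A$, then $f_F$ is an $A$-extension of $f_{F'}$.
\end{lemma}

\begin{proof}
Lift the elements of $\mathcal P_x$ to $\hat S$, restrict them to $F'$, pass to the quotient $F'/F$ and precompose with $A$. The resulting charts are preserved by $f_F$ and by the holonomies. Those of a given fibre form one $A$-orbit. The approximation property follows from the local sections and Effros' theorem.
\end{proof}

\begin{lemma}\label{l.admissible}
If the centre exponents are all equal, then $G'$ can be chosen so that $(\hat S,G)$ is admissible.
\end{lemma}

\begin{proof}
Let $Df$ act on the bundle of full flags of $E^c$. The derivatives of $h^s$ and $h^u$ provide holonomies for this cocycle. The derivative of the action of a linear map $T$ on flags is bounded by a constant times a power of $\|T\|\|T^{-1}\|$. So the fibre exponents vanish for any invariant probability projecting to $\mu$. Theorem~\ref{t.IP} gives a continuous family of probabilities $m_p$ on the flag manifolds, invariant under the holonomies. It is $Df$-invariant almost everywhere, hence everywhere. So $DG_p$ preserves $m_p$. The stabiliser of a probability on the full flag manifold is amenable \cite[Section~3.2]{Zim84}.

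Let $\Lambda$ be the Zariski closure of $DG_p$. It has finitely many connected components. Let $G'$ be the preimage of the identity component $\Lambda^0$. A subspace with finite $DG'$-orbit has finite $\Lambda$-orbit. So it is fixed by $\Lambda^0$, together with its orientation.
\end{proof}

\begin{lemma}\label{l.density}
Suppose that $f$ is symplectic or has absolutely continuous centre foliation. Then the centre exponents add up to zero, and $G$ preserves a continuous positive density on $S$.
\end{lemma}

\begin{proof}
We first find a continuous positive $Df$-invariant density on $E^c$. A symplectic form restricts to a non-degenerate form on $E^c$ \cite[Section~2.2]{CV22}, and we take its top power. In the other case, let $\varrho$ be the density of the conditional measures. Then
\[
\log|\det Df|_{E^c}|=\log\varrho-\log\varrho\circ f\qquad\text{$\mu$-almost everywhere.}
\]
The left-hand side is H\"older. By \cite[Theorem~A, part~III]{Wil13}, $\log\varrho$ agrees almost everywhere with a continuous solution.

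The claim on the exponents follows. For the other claim we argue as in \cite[Section~4.4]{CV22}. Relative to the invariant density, the Jacobian of $h^s$ at $p$ equals that of $f^n\circ h^s\circ f^{-n}$ at $f^n(p)$. The latter map is a stable holonomy between fibres whose distance tends to zero, so its Jacobian tends to $1$. Hence $h^s$ preserves the density, and so does $h^u$.
\end{proof}

\section{Primitive actions}\label{s.primitive}

\begin{proposition}\label{p.primitive}
Let $(X,G)$ be a primitive admissible $C^1$ homogeneous space. Assume that there are a $C^2$ homogeneous space $(X',G)$ and an equivariant $C^1$ submersion $X'\to X$ with connected fibres.
\begin{itemize}
\item[(a)] If $X=X'$, then $G$ acts through a group of isometric, affine, projective or sliding type.
\item[(b)] If $G$ preserves a continuous positive density on $X$, then it acts through a group of isometric or affine type.
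\end{itemize}
\end{proposition}

The proof occupies this section. Fix $E$ as in Lemma~\ref{l.conformal} and a continuous metric on $E$ in the invariant conformal class. Let $\lambda(g,q)$ be the factor by which $Dg$ stretches $E_q$. Piecewise $C^1$ paths tangent to $E$ are called \emph{horizontal}.

\subsection{Horizontal paths}

\begin{lemma}\label{l.horizontal}
There is an invariant $C^1$ foliation $\cL$ of $X$, with $E\subset T\cL$ and with dense leaves, such that the infimum $\rho$ of the lengths of horizontal paths is a distance on each leaf and defines the leaf topology.
\end{lemma}

\begin{proof}
We work in $X'$. Let $E_1$ be the preimage of $E$. Let $E_{j+1}$ be spanned by $E_j$ and the brackets of its $C^1$ sections. Inductively, each $E_j$ is invariant, hence is a $C^1$ subbundle by Lemma~\ref{l.graph}. The sequence stabilises at an involutive bundle $E_\infty$, which is tangent to a $C^1$ foliation.

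We now follow Krener~\cite{Kre74}. Fix $q$, a small $\varepsilon>0$, and a $C^1$ frame of $E_1$ near $q$. Consider all compositions $\Phi_t$ of flows of the frame fields, with times $t=(t_1,\dots,t_m)$ and $\sum|t_i|<\varepsilon$. Choose a composition and a parameter $t^*$ for which $t\mapsto\Phi_t(q)$ has the largest possible rank. Near $t^*$ its image is a $C^1$ submanifold $M$. All the frame fields are tangent to $M$, for otherwise one more flow would increase the rank. If two $C^1$ vector fields are tangent to $M$, their flows preserve $M$ locally, and so their bracket is tangent to $M$. By induction $E_\infty\subset TM$. Hence $M$ is open in its leaf. Then $\Phi_{t^*}^{-1}(M)$ is a neighbourhood of $q$ in the leaf, and its points are joined to $q$ by paths tangent to $E_1$ of length $O(\varepsilon)$.

The leaves are unions of fibres of $X'\to X$. So they project to a $C^1$ foliation $\cL$ with the stated property of $\rho$. The leaves of $\cL$ are dense by Lemma~\ref{l.blocks}(b) and primitivity.
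\end{proof}

Fix a point $p$, its leaf $L$, the universal cover $\tilde L$, and a lift $\tilde p$ of $p$. Let $\tilde G$ be the group of all lifts to $\tilde L$ of elements of $G_L$. It is transitive. Let $\dist_L$ be the complete length distance on $\tilde L$ induced by a Riemannian metric on $X$. For a homeomorphism $a$ of $\tilde L$ put
\[
\|a\|=\sup_z\dist_L(z,az).
\]

\begin{lemma}\label{l.small}
For every small $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\tilde g\in\tilde G$ be a lift of an element $g$ which is uniformly $\delta$-close to the identity of $X$. If $\dist_L(z,\tilde gz)<\varepsilon$ for one point $z$, then $\|\tilde g\|\le\varepsilon$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many foliation boxes. We see that points of $\tilde L$ at distance exactly $\varepsilon$ project to points at distance greater than some $\delta>0$. So the continuous function $z\mapsto\dist_L(z,\tilde gz)$ omits the value $\varepsilon$.
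\end{proof}

\subsection{The action on a leaf}\label{s.leaves}

\begin{lemma}\label{l.leaf}
Suppose that $G$ preserves a continuous positive density, or that $X=X'$ and $\dim L\ge2$. Then the closure $I$ of $\tilde G$ in $\Homeo(\tilde L)$, for the compact-open topology, is locally compact.
\end{lemma}

\begin{proof}
The similarities of a proper metric space with more than one point form a closed locally compact group, by Arzel\`a--Ascoli. If $\lambda(g,p)=1$ for all $g\in G_p$, then $E$ has an invariant metric. In that case $\tilde G$ acts by isometries of the proper space $(\tilde L,\rho)$, and we are done. So assume that some $g\in G_p$ has $\lambda=\lambda(g,p)<1$, and lift it so as to fix $\tilde p$.

\emph{First case: there is an invariant density.} For $h\in G_p$ let $J(h)$ be the absolute value of the determinant of $Dh$ on $T_p\cL$. If $\lambda(h,p)<1$, then the iterates of $h$ shrink a small $\rho$-ball around $p$ exponentially fast. This ball is a neighbourhood of $p$ in the leaf, and its leaf volume decays exponentially. Taking the ball small enough, we conclude that $J(h)<1$. So the subgroup
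\[
\{(\log\lambda(h,p),\log J(h)):h\in G_p\}\subset\RR^2
\]
misses the set $\{x<0,\ y\ge0\}$. A subgroup that spans $\RR^2$ has a dense set of directions, so this one lies in a line. Hence $J=\lambda(\cdot,p)^\kappa$ for some $\kappa>0$.

It follows that each density on $T_q\cL$ determines a norm on $E_q$ in the conformal class, in a way that is continuous, equivariant and homogeneous of degree $1/\kappa$. Now transport a transverse density from $\tilde p$ to all of $\tilde L$ by the linear holonomy of $\cL$. Dividing the invariant density by it, we get a density on $\tilde L$ which each element of $\tilde G$ multiplies by a constant. For the corresponding metric on $E$, the group $\tilde G$ acts by similarities of the horizontal distance. Small closed balls around $\tilde p$ are compact. Applying powers of $g^{-1}$, all of them are. So the space is proper, and the claim follows.

\emph{Second case: $X=X'$.} If $\dim L=2$ then $E=T\cL$, because $C^1$ line fields are integrable. Then $\tilde G$ acts by conformal or anticonformal automorphisms of a simply connected Riemann surface, and the claim follows from uniformisation.

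Let $\dim L\ge3$. By Lemma~\ref{l.graph} we may take the metric on $E$ to be $C^1$. Let $\Omega\subset\tilde L$ be the basin of attraction of $\tilde p$ under $g$. It is open and connected, and its orbits converge exponentially fast. Since $\log\lambda(g,\cdot)$ is Lipschitz,
\[
\sigma(z)=\lim_n\lambda^{-n}\lambda(g^n,z)
\]
is a positive continuous function on $\Omega$. Multiply the norm on $E$ by $\sigma$, and let $\hat\rho$ be the distance defined by horizontal paths in $\Omega$. Then $g$ multiplies $\hat\rho$ by $\lambda$. So $(\Omega,\hat\rho)$ is proper, and hence geodesic.

Given $z\in\Omega$, Effros' theorem provides $k_n\to1$ in $G$ with lifts that send $\tilde p$ to $g^nz$. In the new metric, the conformal factor of $g^{-n}k_ng^n$ tends to $1$ uniformly on compact sets, and the same holds for the inverses. So a subsequence converges to an isometry of $\Omega$ that sends $\tilde p$ to $z$. Le Donne~\cite{LD15} proved that a locally compact, geodesic, isometrically homogeneous metric space with a dilation is a sub-Finsler Carnot group. Thus $\Omega$ is such a group $\GG$.

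Elements of $\tilde G$ multiply horizontal lengths by a continuous factor. Where they map part of $\Omega$ into $\Omega$, they are locally bi-Lipschitz and their Pansu differentials are homotheties for the norm of the first layer. So these are also homotheties for the scalar product given by its John ellipsoid. We use the Liouville theorem of Capogna, Cowling~\cite{CC06} and Cowling, Ottazzi \cite[Section~4]{CO15}: in dimension at least $3$, every such map between domains of $\GG$ is the restriction of a unique element of a group $\mathsf S$ acting analytically on a space $Y\supset\GG$. Either $Y=\GG$ and $\mathsf S$ is the group of similarities, or $Y=\GG\cup\{\infty\}$ is the boundary of a rank one symmetric space and $\mathsf S$ is its conformal group. In both cases $\mathsf S$ is closed in $\Homeo(Y)$ and locally compact.

The maps $h:h^{-1}\Omega\to\GG$, for $h\in\tilde G$, therefore form an atlas of $\tilde L$ with transitions in $\mathsf S$. Its developing map $D:\tilde L\to Y$ is a local homeomorphism. It extends the identification $\Omega=\GG$ and intertwines $\tilde G$ with a subgroup of $\mathsf S$. It must send $\partial\Omega$ to $\infty$. So $\partial\Omega$ is discrete and does not separate $\tilde L$, and thus $\Omega$ is dense. A local homeomorphism that is injective on a dense open set is injective. Hence $D$ identifies $\tilde L$ with $\GG$ or $Y$, and $\tilde G$ with a subgroup of its stabiliser in $\mathsf S$.
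\end{proof}

\subsection{From a leaf to the whole space}

We use the theorem of Montgomery, Zippin \cite[Section~6.3]{MZ55}: a second countable locally compact group acting effectively and transitively on a connected manifold is a Lie group.

\begin{lemma}\label{l.Lie}
If $I$ is locally compact, then the closure $A$ of the image of $G$ in $\Homeo(X)$ is a Lie group.
\end{lemma}

\begin{proof}
The group $I$ is a Lie group. Fix a norm on its Lie algebra $\mathfrak i$. Lifting elements of $\mathcal K$, choose $k_z\in\tilde G$ with $k_z\tilde p=z$, for each $z\in\tilde L$, and with $k_{\tilde p}=1$. They are all $C$-bi-Lipschitz for $\dist_L$, for some $C\ge1$. The elements $k_{z'}^{-1}k_z$ with $\dist_L(z,z')\le1$ form a relatively compact subset of $I$. So there are balls $U'\subset U$ around $0\in\mathfrak i$ such that $\exp$ is injective on $U$ and
\[
\Ad(k_{z'}^{-1}k_z)U'\subset U\quad\text{whenever }\dist_L(z,z')\le1 .
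\]
Choose a small $\varepsilon$ such that every $a\in I$ with $\|a\|\le C\varepsilon$ lies in $\exp U'$.

Let $\|a\|\le\varepsilon$ and write $a=\exp Z$ with $Z\in U'$. We claim that $\Ad(k_z^{-1})Z\in U'$ for all $z$. This holds at $\tilde p$. If it holds at $z$ and $\dist_L(z,z')\le1$, then $\Ad(k_{z'}^{-1})Z$ lies in $U$. Its exponential $k_{z'}^{-1}ak_{z'}$ lies in $\exp U'$, by the choice of $\varepsilon$. By injectivity the claim holds at $z'$, and so it holds everywhere. Therefore $Z$ belongs to the subspace $\mathfrak b\subset\mathfrak i$ on which
\[
|Z|_*=\sup_z|\Ad(k_z^{-1})Z|
\]
is finite. Since $\mathfrak b$ is finite-dimensional, $|\cdot|_*$ is equivalent on it to the original norm. Moreover,
\[
\|\exp Z\|\le C\sup_z\dist_L\big(\tilde p,\exp(\Ad(k_z^{-1})Z)\tilde p\big),
\]
which tends to zero with $|Z|_*$. We conclude that if $a_n\to1$ in $I$ and $\|a_n\|\le\varepsilon$, then $\|a_n\|\to0$.

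Any sequence in $I$ with $\|a_n\|\le\varepsilon/2$ lies in the relatively compact set $\exp U'$. So a subsequence converges in $I$ to some $a$ with $\|a\|\le\varepsilon/2$. Applying the previous conclusion to $a_na^{-1}$, we see that the convergence is uniform on all of $\tilde L$.

By Lemma~\ref{l.small}, each $g\in G_p$ that is uniformly close to the identity has a lift with $\|\tilde g\|\le\varepsilon/2$. Since $L$ is dense, these elements $g$ form a totally bounded set for the uniform distance on $X$. So they are equicontinuous. By Effros' theorem, every element of $G$ that is uniformly close to the identity is the product of a $C^1$-small element and one of these. Hence a symmetric identity neighbourhood in $A$ is equicontinuous. So $A$ is locally compact, and thus a Lie group.
\end{proof}

\subsection{Lie group actions}

\begin{lemma}\label{l.types}
If $A$ is a Lie group, then it is of isometric or projective type, or is contained in the affine group of a torus. The projective type does not occur if $G$ preserves a continuous positive density.
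\end{lemma}

\begin{proof}
The identity component $A^0$ is transitive. By Lemma~\ref{l.blocks}(b) and primitivity, every non-trivial connected normal subgroup of $A$ has all its orbits dense.

\emph{Suppose that $A^0$ is not semisimple.} Then $A$ has a non-trivial closed connected abelian normal subgroup $V$. Being abelian with dense orbits, $V$ acts freely. Let $W$ be a compact identity neighbourhood in $V$ that contains no non-trivial subgroup. The elements of $\partial W$ move every point of $X$ by more than some $\delta>0$. Let $a\in A_p$ be $\delta$-close to the identity. The map $\alpha(v)=ava^{-1}v^{-1}$ is a continuous homomorphism $V\to V$, and $\alpha(v)$ sends $vp$ to $avp$. So the connected group $\alpha(V)$ misses $\partial W$, and it is trivial. Then $a$ fixes the dense set $Vp$, and so $a=1$.

Thus $X=A^0/\Gamma$ with $\Gamma$ discrete, and $V\Gamma$ is dense in $A^0$. By Auslander's theorem \cite[Theorem~8.24]{Rag72}, the identity component of $\overline{V\Gamma}$ is solvable. So $A^0$ is solvable. By Mostow's theorem \cite[Theorem~3.3]{Rag72}, its nilradical has closed orbits on $X$. They are also dense, so $A^0$ is nilpotent. Its centre then has positive dimension, so the product of the centre with $\Gamma$ is dense. Hence all commutators of $A^0$ lie in $\Gamma$, and by connectedness they are trivial. So $A^0$ is a torus acting simply transitively. Since $A$ normalises it, $A$ acts by affine maps.

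\emph{Suppose that $A^0$ is semisimple.} Let $\mathfrak a_q$ be the Lie algebra of $A_q$. The map $q\mapsto\mathfrak a_q$ is equivariant, and the components of its level sets are blocks. So it is either constant or a finite covering of a compact orbit in a Grassmannian.

If it is constant, then $\mathfrak a_q$ is an ideal that acts trivially, so it is zero. Then $A\to X$ is locally injective. By Effros' theorem the image of $G$ is open in $A$, so it is all of $A$. Thus $A$ acts by $C^1$ maps, and the covering $A^0\to X=A^0/\Gamma$ is a local diffeomorphism by Lemma~\ref{l.graph}. So the linear isotropy of $\Gamma$ is conjugate to $\Ad\Gamma$, which therefore has amenable closure. This closure has finite covolume in $\Ad A^0$, because $\Gamma$ is a cocompact lattice. Hence $\Ad A^0$ is amenable, and $A^0$ is compact.

If the map is a finite covering and $A^0$ is not compact, then $A$ is of projective type. An invariant density would push forward to an invariant probability on the orbit. By Furstenberg~\cite{Fur76}, the non-compact simple factors of $A^0$ would fix the orbit pointwise. Being connected, they would act trivially on $X$, which is impossible.

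Finally, let $A^0$ be compact and semisimple. Its outer automorphism group is finite. So the product of $A^0$ with its centraliser has finite index in $A$. The centraliser commutes with a transitive compact group, so it is equicontinuous and compact. Hence $A$ is compact.
\end{proof}

Lemmas~\ref{l.leaf}, \ref{l.Lie} and~\ref{l.types} prove part (b) of Proposition~\ref{p.primitive}, and part (a) when $\dim L\ge2$.

\subsection{One-dimensional leaves}

It remains to treat $X=X'$ and $\dim L=1$. We show that the action is of sliding type. This is clear if $X$ is a circle, so let $\dim X\ge2$. By admissibility, $\cL$ is orientable.

Let $T$ be a small transversal through $p$. For $g\in G$ near the identity, let $[g]\in T$ be the point where the plaque of $gp$ meets $T$. By Lemma~\ref{l.small} and the density of the leaves, an element near the identity that keeps one point in its plaque keeps every point in its plaque. So $[g]=[g']$ if and only if $g$ and $g'$ act in the same way on plaques. The map $g\mapsto[g]$ is continuous and open. Hence $[g][g']=[gg']$ is a continuous local group law on $T$ near $p$. By Goldbring~\cite{Gol10}, a locally Euclidean local group is locally isomorphic to a Lie group, which we call $\mathsf H$.

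For $q\in X$, the formula $\Psi_q(gq)=[g]$ defines a continuous map from a neighbourhood of $q$ to $\mathsf H$. It is constant on plaques and restricts to a local homeomorphism on transversals. It satisfies $\Psi_q(gz)=[g]\Psi_q(z)$ for $g$ near the identity. So $\Psi_q$ is a $C^1$ submersion, by Lemma~\ref{l.graph}, and $\Psi_{q'}(z)^{-1}\Psi_q(z)$ is locally constant. This means that $\cL$ is a $C^1$ Lie foliation.

Its developing map is a $C^1$ section of a flat bundle. A $C^1$-close smooth section defines a smooth Lie foliation. The two foliations are conjugate: move each point within a transverse disc to the place where the new section takes the old value. Caron, Carri\`ere~\cite{CC80,Car84} proved that an oriented one-dimensional Lie foliation of a closed manifold with dense leaves is conjugate to a linear foliation of a torus. So we may suppose that $X=\TT^n$ and that the leaves are parallel to a vector $w$ with rationally independent entries.

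Any homeomorphism preserving this foliation has the form~\eqref{eq.sliding}. Indeed, write its lift as $Pv+u(v)$, with $P\in\GL(n,\ZZ)$ and $u$ periodic. Since $u$ is bounded, $P$ preserves $\RR w$. Then $u$ modulo $\RR w$ is constant on leaves, hence constant. This finishes the proof of Proposition~\ref{p.primitive}.

\section{Actions on surfaces}\label{s.surfaces}

In this section the action is only $C^1$, so invariant line fields are a priori only continuous. Throughout, $(X,G)$ is a $C^1$ homogeneous space and $X$ is a connected orientable surface.

\subsection{Unique integrability}

\begin{lemma}\label{l.unique}
Every invariant line field on $X$ is uniquely integrable.
\end{lemma}

\begin{proof}
Choose coordinates $(s,y)\in(-3,3)^2$ in which the field is $y'=b(s,y)$ with $|b|\le1/100$. For $q$ near the origin let $\eta_q$ be the largest forward solution starting at $q$. These curves do not cross: if $\eta_q\le\eta_{q'}$ at some time, the same holds at all later times. Elements of $G$ near the identity send such curves to such curves. Put $e=(0,1)$.

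\emph{Claim.} The region between $\eta_{q-\delta e}$ and $\eta_{q+\delta e}$, up to time $1$, has area $O(\delta)$, uniformly for $q$ near the origin.

Cut a fixed short vertical segment through the origin into pieces of length $4\delta$. Their number is of order $1/\delta$. For each piece consider the region, up to time $2$, between the curves starting at its endpoints. These regions have disjoint interiors, so one of them, $R$, has area $O(\delta)$. By Effros' theorem, some $g$ that is $C^1$-close to the identity sends $q$ to the midpoint $q^*$ of the corresponding piece. Then $g(q\pm\delta e)$ is within $\delta/10$ of $q^*\pm\delta e$. The images of the two curves therefore enter $R$ by time $\delta$, and stay there by non-crossing. So $g$ sends the region in the claim into $R$, up to a set of area $O(\delta^2)$. The claim follows, since $g$ has Jacobian close to $1$.

Now let $\eta$ be any solution starting near the origin, say at time $0$, and fix a small $\tau>0$. For $0\le t\le\tau$ put
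\[
\eta^t=\eta_{(t,\eta(t))},\qquad \psi(t)=\int_\tau^1\eta^t(s)\,ds .
\]
For $t<t'$ we have $0\le\eta^t(t')-\eta(t')=o(t'-t)$ uniformly, because $b$ is continuous. The claim gives $0\le\psi(t)-\psi(t')=o(t'-t)$ uniformly. So $\psi$ is constant. Since $\eta^\tau\le\eta^0$, the two curves agree on $[\tau,1]$. In particular $\eta(\tau)=\eta^0(\tau)$. This is forward uniqueness. Backward uniqueness is symmetric.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{p.surface}
Suppose that $G$ preserves a conformal structure or a line field on $X$. Then, up to topological conjugacy, one of the following holds:
\begin{itemize}
\item[(a)] $X$ is the sphere and $G$ acts by M\"obius and anti-M\"obius maps;
\item[(b)] $X=\TT^2$ and $G$ acts by affine maps or by sliding maps;
\item[(c)] $X=\TT^2$ and there is a block $F$ which is a circle.
\end{itemize}
Suppose that $G$ also preserves a continuous positive density. Then it acts by isometries in (a) and by affine maps in (b). In (c), the actions of $G_F$ on $F$ and of $G$ on $X/F$ are both isometric.
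\end{proposition}

\begin{proof}
The conformal case is as in~\cite{CV22}. By the measurable Riemann mapping theorem $X$ is a Riemann surface, and its automorphism group is transitive. So it is the sphere or a complex torus, and in the latter case $G$ acts by affine maps. A divergent sequence of M\"obius maps has a subsequence that pushes any non-atomic probability to a point mass. So a group that preserves a density is relatively compact, hence conjugate into $\operatorname{O}(3)$.

If there is an invariant line field, then $X$ is a torus. By Lemma~\ref{l.unique} the field is tangent to an invariant foliation. By Lemma~\ref{l.blocks} the leaf closures are blocks, so they are circles or are equal to $X$. The first possibility is (c). In the second, the classical theorems of Kneser and Poincar\'e show that the foliation is topologically conjugate to an irrational linear one. Then $G$ acts by maps of the form~\eqref{eq.sliding}, as at the end of Section~\ref{s.primitive}.

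Assume now that $G$ also preserves an area. The foliation has a non-atomic transverse measure of full support, which each $g$ multiplies by a constant, equal to $1$ for $g$ near the identity. For compact leaves take the projection of the area to $X/F$; it is invariant, so the action on $X/F$ is isometric. For dense leaves take the linear transverse measure.

Let $\Psi$ denote the local first integrals defined by this measure. They are monotone on $C^1$ transversals, so one of them is differentiable along a transversal at some point $q$. The projection along the leaves onto that transversal is differentiable at $q$, because the line field is continuous. So $\Psi$ is differentiable at $q$ as a function on $X$. By transitivity, the first integrals are differentiable everywhere. By Effros' theorem $d\Psi$ is continuous. It is not identically zero, so by transitivity it vanishes nowhere.

The vector field dual to $d\Psi$ with respect to the area is continuous, nowhere zero and tangent to the leaves. So it generates a continuous flow $\phi_t$. The group $G$ normalises this flow, and the elements near the identity commute with it. For such elements $\phi_t(gq)=g\phi_t(q)$, so the flow is equicontinuous by Effros' theorem. Its closure $K$ is a compact abelian group normalised by $G$, whose orbits are the leaf closures. An element of $K$ that fixes a point fixes a ball of definite size around it, and so is trivial. Thus $K$ is a circle acting simply transitively on $F$, or a torus acting simply transitively on $X$. Accordingly, $G_F$ acts on $F$ by isometries, or $G$ acts on $X$ by affine maps.
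\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{Proof of Theorem~\ref{thm.surface}}

Suppose that (1) fails. By \cite[Sections~4.1--4.3]{CV22}, the bundle $E^c$ carries a continuous conformal structure, line field or pair of line fields, invariant under $f$ and the holonomies. So it is invariant under $G$. In the case of a pair, pass to the cover given by the subgroup of $G_p$ that fixes both lines; its index is at most $2$. Now apply Proposition~\ref{p.surface} to a component of the fibre, together with Lemmas~\ref{l.dictionary} and~\ref{l.density}.

\subsection{Proof of Theorem~\ref{thm.general}}

Suppose that the exponents are all equal, and take $\hat S$ as in Lemma~\ref{l.admissible}. Its components are orientable blocks. By Lemma~\ref{l.dictionary}, it suffices to find a block $F$ of positive dimension on which $G_F$ acts through a group of one of the four types.

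If $d=1$, take a component. If $d=2$, use Lemma~\ref{l.conformal} and Proposition~\ref{p.surface}. If $d\ge3$, take a block $F\ni p$ of least positive dimension. Then $(F,G_F)$ is a primitive $C^2$ homogeneous space. Its linear isotropy is the restriction of that of $\hat S$ to $T_pF$, so it is admissible. Proposition~\ref{p.primitive}(a) applies.

\subsection{Proof of Corollary~\ref{cor.topology}}

A connected orientable finite cover $S'$ of $S$ is a bundle over a manifold $Q$ of dimension less than $d$, with a fibre $F$ of one of the four types. The group $\pi_1(F)$ is virtually abelian. Indeed, $F$ is a torus, or finitely covers the quotient of a connected Lie group by a subgroup with finitely many components. In the projective case this is because the stabiliser of a subspace is algebraic.

Cover $Q$ by open sets, each contained in a disc, with multiplicity at most $d$. The fundamental groups of the components of their preimages have amenable images in $\pi_1(S')$. By Gromov's vanishing theorem \cite[Section~3.1]{Gro82}, a closed $d$-manifold with such a cover has zero simplicial volume. Simplicial volume is multiplicative under finite covers, so that of $S$ vanishes too.

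Let $S$ be aspherical, and let $\Delta$ be the image of $\pi_1(F)$ in $\pi_1(S')$. If $\Delta$ were trivial, the contractible universal cover of $S'$ would be a bundle with fibre $F$ over a simply connected manifold. This is impossible: the top non-zero corner of the Serre spectral sequence, with $\ZZ/2$ coefficients, survives. So $\Delta$ is a non-trivial, torsion-free, finitely generated, virtually abelian normal subgroup. A characteristic abelian subgroup of finite index in $\Delta$ is as required.

\subsection{Proof of Theorem~\ref{thm.tower}}

By Lemma~\ref{l.density} the centre exponents add up to zero. So if (1) fails they all vanish. Take $\hat S$ as in Lemma~\ref{l.admissible}; it has an invariant continuous positive density. If $d=1$, the action on each component is isometric. If $d=2$, use Lemma~\ref{l.conformal} and Proposition~\ref{p.surface}. In both cases Lemma~\ref{l.dictionary} gives (2).

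Let $d\ge3$, and let $G_p$ now denote the stabiliser of a point $p\in\hat S$. Choose a maximal chain of blocks
\[
\{p\}=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_k ,
\]
where $F_k$ is the component of $p$. The dimensions increase strictly, so $k\le d$. We check the hypotheses of Proposition~\ref{p.primitive}(b) for $X=F_i/F_{i-1}$ and $X'=F_i$, with the group $G_{F_i}$. The space $X$ is primitive by maximality, and $X'\to X$ is a $C^1$ submersion by Lemma~\ref{l.blocks}(a).

A $C^1$ submersion of closed manifolds pushes a continuous positive density to another one, and the ratio of the two is a density on the fibres. So every $F_i$ and every $X$ has an invariant continuous positive density.

It remains to check admissibility. The isotropy group of $X$ is $H=G_{F_{i-1}}$. Let $M$ and $M_p$ be the closures of the images of $H$ and of $G_p$ in the linear group of the tangent space of $X$. The group $G_p$ acts there as on a subquotient of $T_p\hat S$, so $M_p$ is amenable. The invariant probability on $F_{i-1}=H/G_p$ pushes forward to an $M$-invariant probability on $M/M_p$. Hence $M$ is amenable.

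Next, consider an oriented subspace with finite $H$-orbit. It is fixed by $G_p$, because $\hat S$ is admissible. Its stabiliser in $H$ is open and contains $G_p$. Since $F_{i-1}$ is connected, this stabiliser is transitive on $F_{i-1}$, and so it equals $H$.

Proposition~\ref{p.primitive}(b) and Lemma~\ref{l.dictionary} now give (2), with $N_i=N_{F_i}$. Finally, in case (2) a finite cover of $S$ is an iterated bundle whose fibres have finitely generated virtually abelian fundamental groups. Virtually polycyclic groups are closed under quotients and extensions. So $\pi_1(S)$ is virtually polycyclic.

\section{Examples and open problems}\label{s.examples}

\begin{example}\label{ex.SW}
Shub, Wilkinson~\cite{SW00} constructed accessible volume-preserving diffeomorphisms $f_1$ of $\TT^3$ with non-zero centre exponent, arbitrarily close to the product of an Anosov automorphism with the identity. Then $f=f_1\times f_1$ belongs to $\cF(\TT^6,\TT^2)$, and its two centre exponents are equal and non-zero. It acts trivially on the homology of the fibres. So, in a tower as in Theorem~\ref{thm.tower}, every step would be isometric, and distinct points of a fibre could not be asymptotic. But the Pesin stable or unstable manifolds in the fibres provide such points. Hence Theorem~\ref{thm.tower} fails for general volume-preserving maps.
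\end{example}

\begin{example}\label{ex.Sol}
Let $\Sol=\RR\ltimes\RR^2$, where $t\in\RR$ acts by $\operatorname{diag}(e^t,e^{-t})$. Let $S=\Sol/\Gamma$ be a compact quotient and $g_0$ an Anosov automorphism of $\TT^2$. For a smooth map $a:\TT^2\to\Sol$ close to the identity, put
\[
f(x,s)=(g_0(x),a(x)s).
\]
This is a volume-preserving $2$-bunched skew-product, and its holonomies are left translations. Its centre exponents are $0$ and $\pm\int\tau$, where $\tau$ is the $\RR$-component of $a$.

As in \cite[Section~5.3]{CV22}, take two small $su$-quadrilaterals, each joining a common periodic point to another periodic point. Let $a$ be trivial on the orbits of their corners, except at one heteroclinic corner of each. At these two points let it take the values $(\varepsilon,0,0)$ and $(0,\varepsilon,\varepsilon)$. Up to inversion, these are then the holonomies around the quadrilaterals. The holonomies of loops that contract through $su$-loops form an arcwise connected subgroup, which is a connected Lie subgroup by Yamabe's theorem. No proper connected Lie subgroup contains both elements. So the subgroup is $\Sol$, and $f$ is accessible. Modifying $a$ away from those orbits, we arrange that $\int\tau=0$.

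All the centre exponents now vanish, and $\pi_1(S)$ is not virtually nilpotent. The holonomies bring some pairs of distinct points arbitrarily close together. So no holonomy-invariant tower consists of isometric steps only.
\end{example}

Our results fall short of a complete answer in three respects.

First, for $d\ge3$ we have not been able to replace $2$-bunching by centre bunching. The stronger condition is what makes invariant subbundles $C^1$. Lemma~\ref{l.unique} takes its place on surfaces, but that proof uses the order of solutions in the plane.

Second, for a general volume-preserving map with $d\ge3$, Theorem~\ref{thm.general} gives only the first step of a tower. Without an invariant density on the fibres, amenability need not pass to quotients. For instance, the diffeomorphism group of a surface of genus $2$ acts transitively on its projectivised tangent bundle, with triangular linear isotropy. We do not know whether such a group can arise from a volume-preserving system with equal centre exponents.

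Third, our normal forms are topological. We make no claim about their smoothness transversely to the fibres.

\end{document}
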